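\documentclass[10pt]{llncs}
\usepackage{amssymb,amsmath}

\newtheorem{fact}{Fact}
\newtheorem{invariant}{Invariant}
\newcommand{\cT}{{\cal T}}
\newcommand{\cD}{{\cal D}}
\newcommand{\find}{\mathtt{find}}
\newcommand{\gap}{\mathtt{gap}}
\newcommand{\report}{\mathtt{report}}
\newcommand{\rng}{\mathtt{rng}}
\newcommand{\lead}{\mathtt{lead}}
\newcommand{\Flush}{\mathtt{Flush}}

\begin{document}

\title{A Sublogarithmic Algorithm for the Dynamic Planar Convex Hull Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We show that a planar convex hull can be maintained on the word RAM in $o(\log n)$ time per operation. Our data structure answers extreme-point queries in $O(\log n/\log\log n)$ worst-case time and performs insertions and deletions in $O(\log n/\log\log n)$ expected amortized time. For polylogarithmic word size, this time per operation matches the known cell-probe lower bound. We also compute the convex layers of $n$ points in the plane in $n\cdot 2^{O(\sqrt{\log\log n})}$ expected time.
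\end{abstract}

\section{Introduction}
A point $p$ of a planar set $P$ is \emph{extreme} in direction $u$ if it maximizes the scalar product $u\cdot p$ over $P$. In the \emph{dynamic convex hull} problem, points are inserted into and deleted from $P$, and a query asks for an extreme point in a given direction. The first \emph{convex layer} of $P$ consists of the vertices of its convex hull. Each further layer consists of the hull vertices of the points that belong to no earlier layer. For both problems, logarithmic time per point is optimal when the coordinates are real numbers. We prove that both can be solved faster when the coordinates are integers that fit into a machine word.

{\bf Previous and Related Work.}
Overmars and van Leeuwen~\cite{OL81} maintained the hull with $O(\log^2 n)$ update time and $O(\log n)$ query time. Keeping this query time, Chan~\cite{C01} reduced the amortized update time to $O(\log^{1+\varepsilon}n)$. Brodal and Jacob~\cite{BJ00} and Kaplan, Tarjan, and Tsioutsiouliklis~\cite{KTT01} reduced it to $O(\log n\log\log n)$. Finally, Brodal and Jacob~\cite{BJ02,JB19} reached $O(\log n)$ and proved that this is optimal on the algebraic real RAM. Faster updates are known for restricted sequences, such as updates at the ends of a simple path~\cite{BBW24}; see~\cite{HRR26} for recent practical work. Chazelle~\cite{Ch85} computed the convex layers in $O(n\log n)$ time, and Hershberger and Suri~\cite{HS92} obtained the same total time for an arbitrary sequence of deletions.

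Algebraic lower bounds do not apply to the word RAM. In this model Chan and P\v{a}tra\c{s}cu~\cite{CP10} solved offline point location and the three-dimensional convex hull problem in $n\cdot2^{O(\sqrt{\log\log n})}$ time, and Buchin and Mulzer~\cite{BM11} reduced Delaunay triangulation to sorting. The work closest to ours is that of Demaine and P\v{a}tra\c{s}cu~\cite{DP07}. They answer dynamic hull queries in $O(\log n/\log\log n)$ time, at the price of polylogarithmic update time. They also prove that $\Omega(\log n/\log\log n)$ query time is necessary when the update time and the word size are polylogarithmic.\footnote{The reduction is from the marked ancestor problem~\cite{AHR98}. In the dual terms of section~\ref{sec:env}, represent a marked node with leaves $i,\ldots,j$ by the line that meets $y=-x^2$ at $x=i-1/2$ and $x=j+1/2$. Leaf $x$ has a marked ancestor iff the lowest line at $x$ is below $-x^2$.} Their result leaves open whether the updates can be sublogarithmic too. To our knowledge, no structure with $o(\log n)$ update time and polylogarithmic query time was known, and neither was an $o(n\log n)$ algorithm for convex layers.

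{\bf Our Results.}
We support extreme-point queries in $O(\log n/\log\log n)$ worst-case time and updates in $O(\log n/\log\log n)$ expected amortized time. Hence, for polylogarithmic word size, the optimal time per operation is $\Theta(\log n/\log\log n)$. If there are only deletions, we maintain the hull explicitly in $2^{O(\sqrt{\log\log n})}$ expected time per point. This gives the convex layers in $n\cdot2^{O(\sqrt{\log\log n})}$ expected time, which is $o(n\log^{\varepsilon}n)$ for every $\varepsilon>0$.

The upper bounds hold for every word size $w\ge\log n$, and randomness affects only the running time. Unlike~\cite{BJ02}, we do not treat tangent queries and we do not achieve linear space. The lower bound does not exclude even faster updates with the same query time.

{\bf Overview.}
Our starting point is the idea behind Nekrich's algorithm for three-dimensional layers of maxima~\cite{N10}. A structure with slow updates is applied only to sparse auxiliary staircases, which stay close to the true ones and change rarely. The exact answer is then found in a small group. In section~\ref{sec:add} we carry this idea over from staircases to lower envelopes of lines. The new difficulty is to find the lines that an auxiliary envelope uncovers as it moves, without spending logarithmic time on each. We use $O(\log\log n)$ auxiliary envelopes, arranged so that all questions that can ever be put to an edge are known when the edge is created. This turns the online search into offline point location and yields the deletion-only structure.

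In section~\ref{sec:fast} we give a fully dynamic structure whose queries and insertions already have the desired cost, but whose deletions take $O(\log^4n)$ time. It is a hull tree of large degree, as in~\cite{DP07}. An insertion spends constant amortized time per level; the proof rests on a bound for the number of distinct vertices that an envelope can have over time.

In section~\ref{sec:fin} we combine the two structures. The framework is Chan's interval tree~\cite{C01}, with the lazy and forced moves of Brodal and Jacob~\cite{BJ02,JB19}. Their solution needs an intricate procedure for merging deletion-only hulls. Our deletion-only structure is cheap enough to be rebuilt from scratch at each merge.

\section{Lower Envelopes}
\label{sec:env}
Points and directions have $O(w)$-bit integer coordinates. The machine has the usual operations, including multiplication and division, and can draw random words. A deletion is given a pointer to the point.

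We map a point $(a_1,a_2)$ to the line $y=a_1x+a_2$. If $u_2<0$, then a point is extreme in direction $(u_1,u_2)$ iff its line is lowest at $x=u_1/u_2$. A second copy of the structure, built on the points $(-a_1,-a_2)$, handles $u_2>0$. A horizontal direction is tilted by $2^{-\Theta(w)}$.

To remove degeneracies, we give each point a distinct $O(w)$-bit number $i$ and replace it by $(\Gamma a_1+i,\Gamma a_2+i^2)$, where $\Gamma=2^{\Theta(w)}$ is large enough. A point that is extreme after this change was extreme before it. The orientation determinant $\Delta$ of three points becomes $\Gamma^2\Delta+\Gamma\Delta'+\Delta''$, where $\Delta'$ is an integer and $\Delta''$ is a nonzero Vandermonde determinant. So it is nonzero, and it keeps its sign if $\Delta\ne0$. Thus the slopes are distinct and no three lines are concurrent. The abscissae of all intersections and queries are $O(w)$-bit rationals in $(-M,M)$, for some $M=2^{O(w)}$. Scaling and rounding turns them into integer keys with the same order.

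We write $p\prec q$ if the line $p$ has a larger slope than $q$. A line is \emph{alive} until it is deleted; a line that is inserted again counts as a new line. Let $E(S)$ be the lower envelope of the alive lines of $S$ over $[-M,M]$. Its lines appear from left to right in the order $\prec$, and the first and the last alive line always appear. A \emph{vertex} is the intersection of two consecutive lines of $E(S)$. Let $I(\ell,S)=[\alpha,\beta)$ be the projection of the edge of $\ell$ on the $x$-axis, without its right end. We call $\ell$ \emph{visible} in $S$ if it has an edge; otherwise $\ell$ is \emph{hidden} and $I(\ell,S)=\emptyset$. The query $\find(x)$ returns the line $\ell$ with $x\in I(\ell,S)$. The next fact is immediate.

\begin{fact}\label{fact:mono}
If $\ell\in S\subseteq S'$, then $I(\ell,S')\subseteq I(\ell,S)$. When a line $g$ is deleted from $S$, the other visible lines stay visible. Their intervals do not change, except that the intervals of the at most two neighbors of $g$ on $E(S)$ grow.
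\end{fact}

We use four known results.
\begin{itemize}
\item[(T1)] A \emph{fusion node} stores $w^{O(1)}$ keys and supports updates, predecessor search, and selection by rank in $O(1)$ time~\cite{PT14}.
\item[(T2)] An exponential tree on $n$ keys supports updates and predecessor search in $O(\sqrt{\log n})$ worst-case time~\cite{AT07}.
\item[(T3)] The envelope of $n$ lines can be kept as a linked list under deletions in $O(n\log n)$ total time, including preprocessing~\cite{HS92}.
\item[(T4)] A batch of $n$ points can be located in a connected polygonal subdivision with $m$ edges in $n\cdot2^{O(\sqrt{\log\log m})}+O(m)$ time~\cite{CP10}.\footnote{Our subdivisions have $O(w)$-bit rational vertices, and no query point lies on an edge. All relevant distances are at least $2^{-O(w)}$, so we can scale by $2^{O(w)}$ and round the vertices to integers without changing the answers.}
\end{itemize}

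It is convenient to fix a \emph{capacity} $N=2^\lambda$, where $\lambda=O(w)$. A structure of capacity $N$ starts empty and accepts at most $N$ insertions. We call it a \emph{$\gamma$-structure} if $\find$ takes $O(\lambda/\log\lambda)$ worst-case time and every fixed sequence of updates with $d$ deletions takes expected total time
\[O(N\lambda/\log\lambda+d\lambda^\gamma).\]

\section{Fast Insertions, Slow Deletions}
\label{sec:fast}
In this section we construct a deterministic $4$-structure. The lines are stored in the order $\prec$ in the leaves of a weight-balanced B-tree~\cite{AV03} with branching parameter $B=\lambda$. The leaf of a deleted line is only marked, and it is reused if that line returns. The tree has height $H=O(\lambda/\log\lambda)$. A node of height $t$ has $O(B)$ children and $O(\min(N,B^t))$ leaves. We regard a split as replacing one node by two new ones; $O(1+N/B^t)$ nodes of height $t$ are ever created.

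Let $E_v$ be the envelope of the lines below a node $v$. A vertex of $E_v$ is a \emph{bridge} of $v$ if its two lines belong to different children of $v$. Each child contributes a contiguous part of $E_v$, so $v$ has $O(B)$ bridges. The node $v$ stores its first and last alive lines and three fusion nodes. One holds the slopes that separate the children. The other two hold the bridges, keyed by abscissa and by the slope of the left line. In addition, each line $p$ has a fusion node with the bridges whose right line is $p$, keyed by height, and a symmetric one for the bridges whose left line is $p$. A bridge can be added or removed in $O(1)$ time.

To answer $\find(x)$ in $v$, we take the last bridge with abscissa at most $x$ and continue in the child that contains its right line. If there is no such bridge, we continue in the child that contains the first alive line. A query takes $O(H)$ time.

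Although $E_v$ is not stored explicitly, we can walk along it.
\begin{fact}\label{fact:walk}
The neighbors on $E_v$ of a given line $p$ of $E_v$ can be found in $O(1)$ time.
\end{fact}
\begin{proof}
Suppose that $p$ is not the first line of $E_v$. Let $q$ be its left neighbor and let $u$ be the lowest common ancestor of $q$ and $p$. The point $q\cap p$ is the left vertex of $p$ on the envelope of every node on the path from $u$ to $v$. It is a bridge of $u$ and of no other node on this path. Hence it is the highest bridge with right line $p$ whose height is at most that of $v$, and one predecessor search finds it. The right neighbor is symmetric. \qed
\end{proof}

For a slope $\sigma$, let $\gap(v,\sigma)=(p,p')$, where $p$ is the last line of $E_v$ with slope at least $\sigma$ and $p'$ is the first one with slope less than $\sigma$. Either line may be missing. In $O(1)$ time we can recognize and answer the cases in which a line is missing or $p\cap p'$ is a bridge of $v$. In the remaining case both lines lie in the child $c$ whose slope range contains $\sigma$, and $\gap(v,\sigma)=\gap(c,\sigma)$. So $\gap$ can be computed for all nodes on the search path of $\sigma$ in $O(1)$ time per node.

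Suppose that a predicate holds for a prefix of the vertices of $E_v$ and can be evaluated in $O(\lambda)$ time. We can find the end of this prefix by binary search over the leaves below $v$: we descend from $v$, search among the children at each node, and test a slope $\sigma$ by evaluating the predicate at $\gap(v,\sigma)$. There are $O(H\log B)=O(\lambda)$ tests. This \emph{slow search} takes $O(\lambda^2)$ time.

{\bf Deletions.} We mark the leaf and recompute the data of its ancestors from the bottom up. The envelopes of two nonempty children $c,c'$ of a node cross exactly once, because their slope ranges are disjoint. The line of $E_c$ through the crossing is found by a slow search in which a vertex is compared with $E_{c'}$ by a $\find$ query. The line of $E_{c'}$ is found in the same way. The usual stack algorithm for lines sorted by slope, applied to the envelopes of the children, now yields all bridges of the node with $O(B)$ crossing computations. A deletion takes $O(HB\lambda^2)=O(\lambda^4)$ time.

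{\bf Insertions.} Let $\ell$ be the new line and $\sigma$ its slope. Before changing anything, we do the following for every node $v$ on the search path. Let $(p,p')=\gap(v,\sigma)$. The line $\ell$ will appear on $E_v$ iff $p$ or $p'$ is missing or $\ell$ passes below $p\cap p'$. If it will appear and $p$ exists, we walk to the left: while $p$ has a left neighbor $q$ and $\ell$ passes below $q\cap p$, we \emph{step over} the vertex $q\cap p$ and set $p=q$. The walk ends at the future left neighbor of $\ell$. If it has not ended after $\lambda^2$ steps, we finish with a slow search. This is possible because $E_v-\ell$ is increasing to the left of the gap. The future right neighbor is found symmetrically.

Then we add the leaf. In each node where $\ell$ appears, we remove the bridges between its two neighbors; they are consecutive in the fusion nodes. We add those new vertices that are bridges and update the first and last lines. The removal of a bridge is charged to its creation.

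Finally we split the nodes that have become too heavy, one at a time. If the root must be split, it first receives a new parent. Let $v$ have height $t$. Its parent gains at most one bridge, namely a vertex that joins the two halves of $v$. We find this vertex before the split with one $\gap$ computation, in $O(t)$ time. The data of the halves are computed from their sorted leaves in $O(B^t)$ time. Thus all splits cost $O(N)$ per height.

It remains to count the steps, which also pay for the slow searches of the insertions. The usual argument for insertion-only hulls fails, because one deletion can restore many vertices. We use the following bound, which is proved in Appendix~A.

\begin{lemma}\label{lemma:vertices}
If an initially empty set of lines undergoes $n$ insertions and $d$ deletions, then $O(n+d\log n)$ distinct vertices ever appear on its envelope.
\end{lemma}

Fix a height $t$. The lines that are eventually deleted make at most $2d\lambda^2$ steps at this height. If a line that is never deleted steps over a vertex of $E_v$, then that vertex never returns to $E_v$. So it suffices to count the distinct vertices of each $E_v$. We apply Lemma~\ref{lemma:vertices} to the lifetime of $v$, treating its initial lines as insertions. The number of insertions is at most the final number of leaves of $v$ plus the number of deletions in $v$. Summing over all nodes of height $t$ gives $O(N+d\lambda)$ vertices. Hence all updates take $O(NH+d\lambda^4)$ time.

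\begin{lemma}\label{lemma:base}
There is a deterministic $4$-structure.
\end{lemma}

\section{Additional Envelopes}
\label{sec:add}
We now maintain $E(P)$ for a set $P$ of $n$ lines under deletions. The deletions arrive online, but they do not depend on our random choices. The structure (T3) is too slow for $P$ itself, so we apply it only to sparse samples and to small groups. Nested samples with conflict lists are a standard tool for static problems~\cite{CS89,C00}; our task is to keep the lists up to date in sublogarithmic time per entry.

We may assume that $n$ exceeds a large constant. Let $K_0=2^{\lceil\log n\rceil}$ and $\log K_{j+1}=\lceil0.9\log K_j\rceil$. Let $J$ be the first index with $K_J\le\log^{20}n$. Then $J=O(\log\log n)$ and $K_J\ge\log^{18}n$. Each line draws a random integer from $[0,K_0)$ and belongs to the sample $R_j$ if this integer is divisible by $K_j$. Thus $R_0\subseteq\ldots\subseteq R_J\subseteq P$.

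We maintain each additional envelope $E(R_j)$ with (T3) and keep its edges in a balanced search tree. This takes $O((n/K_j)\log n)=O(n)$ expected time. A \emph{cell} of level $j$ is an edge of $E(R_j)$, viewed as a closed segment. When an edge grows, the old cell is destroyed and a new one is created. If $R_j$ has no alive line, there is a single \emph{dummy} cell at height $+\infty$. The \emph{conflict list} $C(e)$ of a cell $e$ contains the lines of $P$ that are alive when $e$ is created and pass through or below some point of $e$. Since there are no insertions, we have the following.

\begin{fact}\label{fact:cover}
If a point $\xi$ lies on or vertically below a current cell $e$, then every alive line that passes through or below $\xi$ belongs to $C(e)$.
\end{fact}

The next lemma says that the additional envelopes change rarely and stay close to each other. It is proved in Appendix~B.

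\begin{lemma}\label{lemma:cells}
The expected number of cells ever created at level $j$ is $O(n/K_j)$, and the expected total size of their conflict lists is $O(n)$. For any constant $c$, with probability at least $1-n^{-c}$, every cell $e$ of every level $j$ satisfies $|C(e)|=O(K_j\log n)$ and, if $j<J$, also $|C(e)\cap R_{j+1}|=O((K_j/K_{j+1})\log n)$.
\end{lemma}

{\bf Preparing a Cell.} Let $f$ be a new cell of level $j<J$ whose conflict list is known. Let $Q=C(f)\cap R_{j+1}$ and $r=|Q|+1$. Let $Z(f)$ be the set of the $O(r^2)$ points in which the lines of $Q$ meet each other or the vertical lines $x=\pm M$. We partition $C(f)$ into $O(r^4)$ classes, so that all lines of a class pass through or below the same points of $Z(f)$.

Each line of $Q$ forms its own class. For the other lines we return to the primal plane, where a point $(x,y)\in Z(f)$ becomes the line $\{(a_1,a_2)\mid a_1x+a_2=y\}$. We build the arrangement of these $O(r^2)$ lines inside a bounding box in $O(r^5)$ time. By general position, the points that correspond to $C(f)\setminus Q$ lie in the interiors of its faces. We locate them with (T4) and make one class for each nonempty face. The time is $|C(f)|\cdot2^{O(\sqrt{\log\log n})}+O(r^5)$.

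For $\xi\in Z(f)$, the operation $\report(f,\xi)$ lists the alive lines of $C(f)$ that pass through or below $\xi$. It compares a fixed representative of each class with $\xi$ and scans the classes that qualify. A deleted line met in a scan is removed from its class, at a total cost of $O(|C(f)|)$. Apart from this, the time is $O(r^4)$ plus the size of the output.

{\bf Computing Conflict Lists.} At the start, and after each deletion, we update the levels in the order $0,1,\ldots,J$. The list of a dummy cell or of a cell of level $0$ is found by scanning $P$. The expected number of such cells is $O(1)$ per level.

Let $e$ be any other new cell, of level $j+1$. A line passes through or below a point of $e$ iff it passes through or below an endpoint of $e$. For each endpoint $\xi$, we find in $O(\log n)$ time a current cell $f$ of level $j$ whose projection contains the abscissa of $\xi$. Since $R_j\subseteq R_{j+1}$, the point $\xi$ lies on or below $f$. By Fact~\ref{fact:cover}, the lines of $R_{j+1}$ that define $\xi$ belong to $C(f)$, and therefore $\xi\in Z(f)$. By the same fact, $\report(f,\xi)$ returns all alive lines of $P$ that pass through or below $\xi$. Hence two calls of $\report$ produce $C(e)$.

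{\bf Recovering the Envelope.} For every cell $e$ of level $J$ we maintain the local envelope $E(C(e))$ with (T3), until $e$ is destroyed. Each line has a list of its occurrences in these cells, so a deletion reaches all local envelopes that it affects. The envelope $E(P)$ lies on or below $E(R_J)$. By Fact~\ref{fact:cover}, the envelopes $E(P)$ and $E(C(e))$ therefore have the same vertices over the projection of $e$.

We store $E(P)$ as a doubly linked list of lines. When a line is deleted, we clear the links to it. Whenever a vertex appears on a local envelope over the projection of its cell, we link its two lines; this includes the initial vertices of a new cell. A vertex of $E(P)$ disappears only when one of its lines is deleted, so the list is correct after every deletion.

{\bf Running Time.} Suppose that the high-probability bounds of Lemma~\ref{lemma:cells} hold. For $j<J$ we have $\log n<K_j^{1/20}$, and hence
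\[r=O(K_j^{1/10}\log n)=O(K_j^{3/20}),\qquad r^5+\log n=O(K_{j+1}).\]
So preparing the cells of level $j$ and computing the lists of level $j+1$ costs $O(K_{j+1})$ per cell of these two levels, plus $2^{O(\sqrt{\log\log n})}$ per list entry. The lists of level $J$ have polylogarithmic size, so the local envelopes cost $O(\log\log n)$ per entry. By Lemma~\ref{lemma:cells}, each of the $O(\log\log n)$ levels contributes $n\cdot2^{O(\sqrt{\log\log n})}$ to the expected time. If the high-probability bounds fail, the algorithm is still correct and takes polynomial time. For large $c$ this adds $O(1)$ to the expectation.

\begin{lemma}\label{lemma:del}
The lower envelope of $n$ lines can be kept as a doubly linked list under any fixed sequence of deletions, given online, in $n\cdot2^{O(\sqrt{\log\log n})}$ expected total time, including preprocessing.
\end{lemma}

\section{Efficient Algorithms for Convex Layers and Dynamic Hulls}
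\label{sec:fin}
{\bf Convex Layers.}
Two copies of the structure of Lemma~\ref{lemma:del} maintain the cyclic list of hull vertices of the perturbed points. This list changes in $O(n)$ places in total. If no three input points are collinear, we repeatedly output the list and delete its points.

In general, we flag the listed points that are not collinear with their two neighbors in the original coordinates. Unless all remaining points are collinear, the flagged points are exactly the true hull vertices. To see this, note that the perturbation preserves nonzero orientations, so every directed edge of the list has all original points on its left or on its line. A listed point that is not a true vertex has only one supporting line, and so it is not flagged. A true vertex is the unique extreme point in some $O(w)$-bit direction, and so it is listed. If it were not flagged, its two edges would run along one line in opposite directions, and all points would lie on that line.

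In each round we output the set of flagged points and delete it. When no point is flagged, the remaining points are collinear, and we finish by sorting them in $O(n\log\log n)$ time~\cite{H04}. If each round deletes its points in a canonical order (say, sorted by input position, again using~\cite{H04}), the deletion sequence depends only on the input.

\begin{theorem}
The convex layers of $n$ points in the plane can be computed in $n\cdot2^{O(\sqrt{\log\log n})}$ expected time in the word RAM model.
\end{theorem}

{\bf Dynamic Convex Hull.}
Given a $\gamma$-structure, we construct a structure of capacity $N=2^\lambda$ with cheaper deletions. Set
\[\mu=\lceil\lambda^{2/3}\rceil,\qquad b=2^\mu,\qquad s=b^3,\qquad h=\lfloor\lambda/\mu\rfloor+1,\qquad m=bh,\]
and fix an integer $z$ with $1\le z\le h$. We may assume that $\lambda$ exceeds a large constant, since otherwise Lemma~\ref{lemma:base} suffices. Then $16m\le4bm\le s\le N$.

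We use the logarithmic method~\cite{BS80} with base $b$. Number the lines in the order of insertion. A \emph{block} of rank $k$, $0\le k<h$, consists of the lines with numbers in an interval $(ib^k,(i+1)b^k]$. It is \emph{formed} when its last line arrives. The maximal formed blocks are \emph{current}. They partition the lines, and there are at most $m$ of them. When a block becomes current, we build the structure of Lemma~\ref{lemma:del} on its alive lines. From now on, visibility refers to the current block $S$ of a line $\ell$, and we write $I(\ell)=I(\ell,S)$. Every abscissa lies in at most $m$ of these intervals. If $S$ has rank $k$, then $S$ and $\ell$ have \emph{tier} $\lfloor k/z\rfloor$.

The interval tree $\cT$ is a B-tree on abscissae. Every node $v$ has a half-open range $\rng(v)$, which is partitioned among its children. An internal node has between $b$ and $2b$ children, except that the root may have as few as two. Initially $\cT$ is one leaf with range $[-M,M)$. The boundaries of the leaves are kept in an exponential tree. The \emph{home} of a visible line $\ell$ is the lowest node whose range contains $I(\ell)$. Each node $v$ stores a set of lines, both in a list and in a $\gamma$-structure $\cD_v$ of capacity $s$. A line need not be stored at its home, and hidden lines may be stored too.

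\begin{invariant}\label{inv:store}
Only alive lines are stored, each in at most one node. Every visible line $\ell$ is stored in a node whose range contains $I(\ell)$.
\end{invariant}

By Fact~\ref{fact:mono}, the answer $\ell$ to $\find(x)$ satisfies $x\in I(\ell)$. So we locate the leaf that contains $x$ and query $\cD_v$ for all nodes $v$ on its path to the root. We return the lowest of the answers, with ties going to the smaller slope.

An update first changes the blocks. Then we delete the following lines from the nodes that store them:
\begin{itemize}
\item[(1)] the deleted line, if the update is a deletion;
\item[(2)] every line whose tier has just increased;
\item[(3)] every other visible line $\ell$ for which $I(\ell)$ is no longer contained in the range of its node. We call this a \emph{forced} removal.
\end{itemize}
Next, all visible lines that are not stored enter a queue. For these steps it suffices to inspect the lines of a new block, or the part of an envelope that was changed by a deletion. We take lines from the queue one at a time and insert each at its home $v$; this is a \emph{placement}. If it is the $s$-th insertion into $\cD_v$, we call $\Flush(v)$ before we continue.

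The procedure $\Flush(v)$ has two stages. First, if $v$ is a leaf that stores more than $s/2$ visible lines, we split it at the median of the left ends of their intervals. An ancestor that reaches $2b$ children is split into two nodes with $b$ children, and a new root is added if necessary. Second, we discard the structures of $v$ and of all split nodes. Each node without a structure receives an empty one. Every line of a discarded structure is then treated as follows:
\begin{itemize}
\item if it is hidden, it is no longer stored;
\item if its home is its old node or one of the halves of that node, it is inserted there at once (this is a \emph{refill});
\item otherwise it enters the queue.
\end{itemize}
Invariant~\ref{inv:store} holds again when the queue is empty.

\begin{fact}\label{fact:refill}
A leaf is always split at an interior point of its range, and a new structure receives at most $3s/4$ refills.
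\end{fact}
\begin{proof}
If the home of $\ell$ is an internal node, then $I(\ell)$ contains a boundary between two of its children. There are at most $2bm\le s/2$ such lines. A leaf that is flushed without a split has at most $s/2$ visible lines. Finally, at most $m<s/4$ intervals share a left end. So the median in a split is larger than the smallest left end, and each half receives at most $s/2+m$ lines. \qed
\end{proof}

The following bounds are proved in Appendix~C.
\begin{lemma}\label{lemma:moves}
A sequence of updates with $d$ deletions causes at most $2zd$ forced removals and $O(Nh)$ placements. It creates $O(Nh/s)$ structures $\cD_v$.
\end{lemma}

It follows that $\cT$ has $O(Nh)$ leaves and height $O(h)$. Hence a query takes $O(\sqrt\lambda+h\mu/\log\mu)=O(\lambda/\log\lambda)$ time.

Now consider the updates. Each line belongs to at most $h$ blocks, so the blocks cost $Nh\cdot2^{O(\sqrt{\log\lambda})}$ by Lemma~\ref{lemma:del}. A home is found with two predecessor searches and a climb in $\cT$, in $O(\sqrt\lambda+h)=O(\sqrt\lambda)$ time. We need one home for each placement and at most $s$ for each discarded structure, and medians are found in linear time. Therefore all work outside the structures $\cD_v$ takes $O(Nh\sqrt\lambda)=O(N\lambda^{5/6})$ expected time.

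Each $\cD_v$ costs $O(s\mu/\log\mu)$ plus $O(\mu^\gamma)$ per deletion. The first term sums to $O(N\lambda/\log\lambda)$. Rules (1), (2), and (3) cause at most $d$, $N\lfloor(h-1)/z\rfloor$, and $2zd$ deletions respectively. The operations applied to the blocks and to the structures $\cD_v$ are determined by the update sequence alone, so their expected time bounds apply. We have proved the following.

\begin{lemma}\label{lemma:boot}
Suppose that a $\gamma$-structure exists, and let $h=\Theta(\lambda^{1/3})$ and $z$ be as above. Then there is a structure of capacity $N$ with query time $O(\lambda/\log\lambda)$ and expected total update time
\[O\Bigl(N\lambda/\log\lambda+\bigl(zd+N\lfloor(h-1)/z\rfloor\bigr)\lambda^{2\gamma/3}\Bigr).\]
\end{lemma}

For $z=h$, Lemma~\ref{lemma:boot} turns a $\gamma$-structure into a $(1/3+2\gamma/3)$-structure; that is, it multiplies $\gamma-1$ by $2/3$. We start with Lemma~\ref{lemma:base} and do this seven times. Since $1+3(2/3)^7<6/5$, we obtain a $(6/5)$-structure. We apply Lemma~\ref{lemma:boot} once more, now with $z=\lceil\sqrt h\,\rceil$. As $d\le N$, the total update time becomes
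\[O\bigl(N\lambda/\log\lambda+N\lambda^{1/6+4/5}\bigr)=O(N\lambda/\log\lambda).\]

It remains to remove the fixed capacity. We divide the updates into phases. A phase that begins with $n$ lines inserts them into a new structure of capacity $N=\Theta(n+1)$, $N\ge2n+2$, and lasts for $\lfloor n/2\rfloor+1$ updates. Its whole cost is charged to the $\Omega(n)$ updates of the preceding phase. The space is bounded by the time spent in the current phase. The answers to queries do not depend on the random choices, so the bounds also hold if updates are chosen on the basis of earlier answers. This gives our main result.

\begin{theorem}
In the word RAM model, a set of $n$ points in the plane can be maintained so that extreme-point queries take $O(\log n/\log\log n)$ worst-case time, and insertions and deletions take $O(\log n/\log\log n)$ expected amortized time. The expected space is $O(n\log n/\log\log n)$.
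\end{theorem}

\section*{Appendix A. Proof of Lemma~\ref{lemma:vertices}}
Call a line \emph{temporary} if it is deleted at some time, and \emph{permanent} otherwise. At any moment, let $F$ be the envelope of the permanent lines inserted so far. We count the vertices of the whole envelope according to the types of their two lines.

{\bf Two Permanent Lines.} Such a vertex is also a vertex of $F$. An insertion creates at most two vertices of $F$, so there are at most $2n$ of them.

{\bf Two Temporary Lines.} Here we use the argument of~\cite{OL81}. Build a static balanced binary tree on the $d$ temporary lines, ordered by slope. At any moment, the envelopes of the present lines in the two subtrees of a node cross at most once. A vertex formed by two temporary lines is this crossing for their lowest common ancestor. Each of the $2d$ updates of temporary lines changes the crossings of $O(\log n)$ nodes. So there are $O(d\log n)$ such vertices.

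{\bf One Line of Each Type.} By symmetry, it suffices to count the vertices $q\cap p$ with $q$ temporary, $p$ permanent, and $q\prec p$. Call a present temporary line $q$ a \emph{candidate} for $p$ if $q\prec p$ and $q$ crosses the edge of $p$ on $F$. At such a crossing the function $q-F$ changes from negative to positive. This function is convex, so at any moment $q$ is a candidate for at most one line.

Let $\lead(p)$ be the candidate for $p$ with the rightmost crossing, if there is one. Suppose that $q\cap p$ is a vertex of the whole envelope. Then it lies on $F$, so $q$ is a candidate for $p$. A candidate with a crossing further to the right would pass strictly below $q\cap p$, which is impossible. Hence $q=\lead(p)$.

It remains to count how often some $\lead(p)$ receives a new value. An update of a temporary line changes the candidates of at most one line. The insertion of a permanent line creates at most one edge of $F$ and shortens at most two. Every other edge either stays the same, and keeps its candidates, or disappears forever. So there are at most $2d+3n$ new values. The three counts add up to $O(n+d\log n)$. \qed

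\section*{Appendix B. Proof of Lemma~\ref{lemma:cells}}
Let $R$ be any subset of $P$. By Fact~\ref{fact:mono}, each line of $R$ becomes visible in $R$ at most once, and each deletion from $R$ extends at most two edges. So $E(R)$ gives rise to at most $3|R|$ ordinary cells and at most one dummy cell. The expected size of $R_j$ is $n/K_j\ge1/2$, which proves the first claim.

For the other claims we apply the method of Clarkson and Shor~\cite{CS89} to the entire history of the envelope. Fix the sequence of deletions. A \emph{configuration} is a tuple $(p,\ell,p',g)$ of distinct lines, in which $p$, $p'$, and $g$ may be missing. Its \emph{segment} is the part of $\ell$ that starts at $p\cap\ell$ and ends at $\ell\cap p'$; the lines $x=-M$ and $x=M$ replace a missing $p$ and $p'$ respectively. Its \emph{moment} is just after the deletion of $g$, or the start if $g$ is missing. We require that
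\begin{itemize}
\item $p\prec\ell\prec p'$, and the segment starts to the left of its end;
\item $p$, $\ell$, and $p'$ are alive at the moment;
\item $g$ passes below some point of the segment.
\end{itemize}
Conditions on missing lines are void. The \emph{killers} of the configuration are the lines other than $p,\ell,p'$ that are alive at its moment and pass through or below some point of its segment.

The segment becomes a new edge of $E(R)$ at this moment iff all lines of the tuple belong to $R$ and no killer does. In that case we say that the configuration \emph{occurs}. The configurations that occur correspond one-to-one to the ordinary cells, and a configuration with $k$ killers gives a conflict list of size at most $k+3$.

Let $R$ contain each line independently with probability $\rho=1/K_j$. A configuration with $a\le4$ lines and $k$ killers occurs with probability $\rho^a(1-\rho)^k$. Since $1-\rho\le(1-\rho/2)^2$ and $k(1-\rho/2)^k\le ke^{-\rho k/2}\le1/\rho$, we have
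\[k\,\rho^a(1-\rho)^k\le\frac{16}{\rho}\,(\rho/2)^a(1-\rho/2)^k.\]
Sum this over all configurations. The left side becomes the expected total number of killers of all cells. The right side becomes $16/\rho$ times the expected number of ordinary cells for a sample with probability $\rho/2$. It is therefore at most $(16/\rho)(3\rho n/2)=24n$. The dummy cell contributes at most $n$ further entries. This proves the second claim.

For the last claim, regard the dummy cell at each of the at most $n+1$ possible moments as a further configuration, whose killers are all alive lines. There are $O(n^4)$ configurations. One with more than $c'K_j\ln n$ killers occurs with probability at most $n^{-c'}$. Next, fix $R_{j+1}$. Then $R_j$ contains each line of $R_{j+1}$ independently with probability $K_{j+1}/K_j$. So a configuration with more than $c'(K_j/K_{j+1})\ln n$ killers in $R_{j+1}$ also occurs with probability at most $n^{-c'}$. A union bound over all configurations and levels, with $c'=c+6$, completes the proof. \qed

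\section*{Appendix C. Analysis of the Interval Tree}
We prove Lemma~\ref{lemma:moves}. A \emph{stay} of a line begins when it is inserted into some $\cD_v$, by a placement or a refill. It ends when the line is deleted from $\cD_v$ or $\cD_v$ is discarded. The range of $v$ does not change during a stay.

{\bf Forced Removals.} Consider a stay of $\ell$ in $v$ that ends with a forced removal. Let $S$ be the current block of $\ell$ at the beginning of the stay. For the analysis we keep track of $E(S)$ even after $S$ has ceased to be current. At the beginning, $I(\ell,S)$ was nonempty and contained in $\rng(v)$. At the end, $I(\ell)$ is not contained in $\rng(v)$, and $I(\ell)\subseteq I(\ell,S)$ by Fact~\ref{fact:mono}. So $I(\ell,S)$ has grown. By the same fact, a neighbor $g$ of $\ell$ on $E(S)$ was deleted during the stay.

We charge the removal to the triple that consists of $g$, the block $S$, and the side of $g$ on which $\ell$ lay. This triple determines $\ell$ and its stay, so it is charged only once. When $g$ was deleted, it had the same current block as $\ell$, because both belong to $S$. By rule (2), the tier of $\ell$ was equal to the tier of $S$ throughout the stay. Hence $S$ is one of the at most $z$ blocks that contain $g$ and have the tier that $g$ had at its deletion. So there are at most $2zd$ forced removals.

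{\bf Placements.} Let $X$ be the number of placements made up to an arbitrary moment. By Fact~\ref{fact:refill}, a structure receives at least $s/4$ placements before it triggers $\Flush$. So there are at most $4X/s$ calls of $\Flush$, and at most as many leaf splits. The tree has fewer internal nodes than leaves, so the total number of splits is at most $8X/s$.

Every placement is preceded by an entry of a line $\ell$ into the queue. At most $Nh$ entries are the first entry of $\ell$ since its current block was formed. For any other entry, $\ell$ has already been placed under its current block and has been visible ever since. Its last stay, in some node $v$, began under this block and ended either with a forced removal or because $\cD_v$ was discarded.

Consider the second case. The node $v$ was the home of $\ell$ when the stay began. Since then $I(\ell)$ has only grown, it has remained inside $\rng(v)$, and no boundary between children of $v$ has been removed. So either $v$ is a leaf, or the interior of $I(\ell)$ still contains such a boundary. If $v$ is not split, it is therefore still the home of $\ell$. If $v$ is split at a point that is not interior to $I(\ell)$, then one of its halves is the home of $\ell$. In both situations $\ell$ is refilled. Thus $\ell$ enters the queue only if $v$ is split at an interior point of $I(\ell)$, and this affects at most $m$ lines per split.

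Using $z\le h$, $d\le N$, and $16m\le s$, we obtain
\[X\le Nh+2zd+8mX/s\le3Nh+X/2.\]
Hence $X\le6Nh$ at all times; in particular, the processing of the queue always terminates. Each call of $\Flush$ and each split creates $O(1)$ structures. Their total number is $O(1+X/s)=O(Nh/s)$. \qed

\end{document}
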